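\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{problem}[theorem]{Problem}
\numberwithin{equation}{section}

\def\Z{\mathbb Z}
\def\Q{\mathbb Q}
\def\R{\mathbb R}
\def\K{\mathbb K}
\def\cO{\mathcal O}
\def\cB{\mathcal B}
\def\cF{\mathcal F}
\def\cP{\mathcal P}
\def\eps{\varepsilon}
\def\SL{\mathrm{SL}}
\def\htmu{\widehat{\mu}^{\times}}

\begin{document}

\title[Multiplicatively badly approximable pairs]{Multiplicatively badly approximable pairs of a real and a $p$-adic number}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $p$ be a prime number. If a real number $\alpha$ and a $p$-adic number $\xi$ are roots of the same irreducible integer quadratic polynomial, then
$$
\max\{|x|,|y|\}\cdot|y\alpha-x|\cdot|y\xi-x|_p
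$$
is bounded away from $0$ on the nonzero integer pairs $(x,y)$. We construct explicitly continuum many pairs $(\alpha,\xi)$ with this property, for $p=449$ and for every other odd prime such that $p^4-1$ is a norm from $\Q(\sqrt2)$. They come from bounded, non-closed orbits of the full diagonal group in $(\SL_2(\R)\times\SL_2(\Q_p))/\SL_2(\Z[1/p])$. Thus the analogue of the conjecture of Cassels, Swinnerton-Dyer and Margulis fails in the space which underlies the $p$-adic Littlewood conjecture. This disproves a conjecture of Tomanov. We also compute, for every $p$, the Hausdorff dimension of the level sets of the uniform exponent of multiplicative $p$-adic approximation.
\end{abstract}

\maketitle

\section{Introduction}

Let $p$ be a prime number and $\xi$ a $p$-adic number. De Mathan asked whether one always has
\begin{equation}\label{eq:dM}
\inf_{xy\neq0}\ |xy|\cdot|y\xi-x|_p=0,
\end{equation}
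where $x,y$ run through the integers. This question led Bugeaud and Schleischitz \cite{BS} to their exponents of multiplicative $p$-adic approximation. It is the case $\alpha=0$ of a conjecture of Einsiedler and Kleinbock \cite{EK}, which predicts that
\begin{equation}\label{eq:EK}
\inf_{xy\neq0}\ |y|\cdot|y\alpha-x|\cdot|y\xi-x|_p=0
\end{equation}
for every $(\alpha,\xi)\ne(0,0)$ in $\R\times\Q_p$ (so that $\xi=0$ has to be excluded in \eqref{eq:dM}). The case $\xi=0$ of \eqref{eq:EK} is the $p$-adic Littlewood conjecture of de Mathan and Teuli\'e \cite{MT}.

When $|y|$ is replaced by the height of $(x,y)$, exceptions appear. Let us call $(\alpha,\xi)$ \emph{multiplicatively badly approximable} if
\begin{equation}\label{eq:bad}
\inf_{(x,y)\neq(0,0)}\ \max\{|x|,|y|\}\cdot|y\alpha-x|\cdot|y\xi-x|_p>0 .
\end{equation}
This holds if $\alpha$ and $\xi$ are roots of an irreducible integral binary quadratic form $f$, because $|f(x,y)|\cdot|f(x,y)|_p\ge1$; see \cite{BB,BM}. As Schleischitz \cite{Sch} points out, it has remained unknown whether uncountably many pairs satisfy \eqref{eq:bad}.

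Behind this question lies a rigidity conjecture. Cassels and Swinnerton-Dyer \cite{CSD} expected that a product of three real linear forms in three variables which is bounded away from $0$ at the nonzero integer points is proportional to an integral form. They showed that this would imply Littlewood's conjecture. Margulis \cite{Mar} conjectured, more generally, that bounded orbits of the diagonal group in $\SL_n(\R)/\SL_n(\Z)$, $n\ge3$, are compact. Tomanov \cite{Tom} extended the conjecture to $\SL_n$ over rings of $S$-integers, provided that the rank is at least two. Its first $p$-adic case concerns the space
$$
X_p=\bigl(\SL_2(\R)\times\SL_2(\Q_p)\bigr)/\SL_2(\Z[1/p]),
$$
by means of which Einsiedler and Kleinbock proved that the exceptions to the $p$-adic Littlewood conjecture have Hausdorff dimension zero.

Statements of this kind are known to fail in positive characteristic, by work of Adiceam, Nesharim and Lunnon \cite{ANL}, Lai and Sprang \cite{LS}, and Huang and Shi \cite{HS}. In characteristic zero, Wang and Wei \cite{WW} have recently found bounded orbits with non-homogeneous closures for symplectic groups and for non-maximal tori of $\SL_n(\R)$. These results do not cover the full diagonal group of $\SL_n$.

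Our main result, stated in Section~2, shows that Tomanov's conjecture is false for $X_{449}$. It provides continuum many explicit pairs satisfying \eqref{eq:bad}. In Section~3 we turn to the uniform multiplicative exponent of \cite{BS} and solve the metrical problem posed there. The proofs occupy Sections~4 to~7.

\section{On multiplicatively badly approximable pairs}

We say that an odd prime $p$ is \emph{admissible} if there are a power $q>1$ of $p$ and integers $a_0,b_0$ with
$$
a_0^2-2b_0^2=q^4-1 .
$$
The prime $449$ is admissible, since
$$
449^4-1=240^2\,(1053^2-2\cdot449^2).
$$

Fix such $p,q,a_0,b_0$ and an arbitrary sequence $\eps=(\eps_n)_{n\ge0}$ of signs $\pm1$. Put $t_n=q^{2^n}$ and define integers $a_n,b_n$ by
\begin{equation}\label{eq:rec}
a_{n+1}+b_{n+1}\sqrt2=(1+\eps_nt_n\sqrt2+t_n^2)(a_n+b_n\sqrt2),\quad n\ge0 .
\end{equation}
The first factor on the right has norm $1+t_n^4$, so $a_n^2-2b_n^2=t_n^4-1$. The limits
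$$
(A,B)=\lim_{n\to\infty}t_n^{-2}(a_n,b_n)\ \text{ in }\R^2,\qquad
(a,b)=\lim_{n\to\infty}(a_n,b_n)\ \text{ in }\Z_p^2
$$
exist, and they satisfy $A^2-2B^2=1$ and $a^2-2b^2=-1$. The quadratic forms
$$
f_\infty(x,y)=Bx^2-2Axy+2By^2,\qquad f_p(x,y)=(a+1)x^2-4bxy+2(a-1)y^2
$$
have discriminants $4$ and $16$. Hence they are products of two independent linear forms, over $\R$ and over $\Q_p$ respectively.

\begin{theorem}\label{main}
Let $p$ be an admissible prime. For every sequence of signs $\eps$, we have
$$
\inf_{(x,y)\in\Z^2\setminus\{0\}}\ |f_\infty(x,y)|\cdot|f_p(x,y)|_p>0 .
$$
\end{theorem}

In particular $B\ne0$ and $a\neq-1$. The numbers
\begin{equation}\label{eq:roots}
\alpha_\eps=\frac{A+1}{B},\qquad \xi_\eps=\frac{2(b+1)}{a+1}
\end{equation}
are roots of $f_\infty(x,1)$ and of $f_p(x,1)$, so the pair $(\alpha_\eps,\xi_\eps)$ satisfies \eqref{eq:bad}.

Each of these two numbers determines $\eps$. Indeed, the maps \eqref{eq:roots} are projections of a conic from one of its points, so they determine $(A,B)$ and $(a,b)$. Suppose that two sequences of signs first differ at the index $n$. Then the two values of $a+b\sqrt2$ differ modulo $t_n^2$. Furthermore, a change of $\eps_m$ alters $\log|A+B\sqrt2|$ by $2\operatorname{artanh}(t_m\sqrt2/(1+t_m^2))$. This quantity is more than halved when $m$ increases by $1$, so the two values of $A+B\sqrt2$ differ as well. We obtain the following answer to the question from \cite{Sch}.

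\begin{corollary}\label{cor:pairs}
For every admissible prime $p$, there are continuum many multiplicatively badly approximable pairs $(\alpha,\xi)$ in $\R\times\Q_p$ such that $\alpha$ and $\xi$ are both transcendental.
\end{corollary}

\begin{corollary}\label{cor:orbits}
For every admissible prime $p$, the full diagonal subgroup of $\SL_2(\R)\times\SL_2(\Q_p)$ has continuum many relatively compact orbits in $X_p$ which are not closed.
\end{corollary}

\begin{proof}
Let $g=(g_\infty,g_p)$ be a pair of matrices of determinant $1$ whose rows are proportional to the linear factors of $f_\infty$ and $f_p$. The product in Theorem~\ref{main} is unchanged when $(x,y)$ is multiplied by $p$, so it is bounded away from $0$ on $\Z[1/p]^2\setminus\{0\}$. The diagonal group preserves the product of the two coordinates at each place. By Mahler's criterion \cite[Section~2.1]{EK}, the orbit of the lattice $g\,\Z[1/p]^2$ is relatively compact.

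If this orbit is closed, then its stabilizer is infinite. In that case $(\alpha_\eps,1)$ is an eigenvector of a non-scalar rational matrix, which happens for only countably many $\eps$. Finally, if two sequences give the same orbit, then their forms $f_\infty$ are, up to a factor, equivalent under $\SL_2(\Z[1/p])$. Hence each orbit arises from only countably many $\eps$.
\end{proof}

Consequently, \eqref{eq:dM}, \eqref{eq:EK} and the $p$-adic Littlewood conjecture cannot be proved for all primes by showing that bounded orbits are compact. We stress that Theorem~\ref{main} does not disprove these three statements. It gives no positive lower bound for the product in \eqref{eq:EK} when $|x|$ is much larger than $|y|$.

The proof takes place in the quaternion algebra $(1-t^2,1+t^2)$ over $\Q(t)$. The map $t\mapsto t^2$ lifts to this algebra and generates a substitution tiling of a plane in a product of two trees. We then specialize $t$ to $q$, and admissibility is the condition under which the specialized algebra is a matrix algebra. Self-similarity under $t\mapsto t^2$ is also the source of the examples in \cite{ANL,LS}. The use of products such as \eqref{eq:rec} was suggested by Bacher's evaluation \cite{Bac} of the Hankel determinants of $\prod(1+\sqrt{-1}\,t^{2^n})$. Other substitution tilings in products of trees appear in \cite{CV}.

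Schinzel's Hypothesis H implies that there are infinitely many admissible primes. Indeed, for $p=449+115200n$, the integer $(p^4-1)/240^2$ is the product of $(p-1)/64$, $(p+1)/450$ and $(p^2+1)/2$. These factors are congruent to $\pm1$ modulo $8$, so they are norms from $\Q(\sqrt2)$ whenever they are prime.

\begin{problem}
Do Corollaries~\ref{cor:pairs} and~\ref{cor:orbits} hold for every prime $p$?
\end{problem}

\section{The level sets of the uniform exponent $\htmu$}

Let $p$ be any prime. Following \cite{BS}, for an irrational $\xi$ in $\Q_p$ we denote by $\htmu(\xi)$ the supremum of the $\mu$ such that
$$
0<|xy|^{1/2}\le X,\qquad |y\xi-x|_p\le X^{-\mu}
$$
can be solved in integers for all large $X$. This exponent is at least $2$, with equality almost everywhere. Problem~3.4 of \cite{BS} asks for the Hausdorff dimension of its level sets.

\begin{theorem}\label{dim}
For $2<\mu\le3$, the sets $\{\xi:\htmu(\xi)\ge\mu\}$ and $\{\xi:\htmu(\xi)=\mu\}$ have Hausdorff dimension
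$$
\Delta(\mu)=\Biggl(\frac{\sqrt2-\sqrt{(\mu-1)(\mu-2)}}{\mu}\Biggr)^{2}.
$$
For $\mu\ge3$, they have dimension $0$.
\end{theorem}

Thus the dimension jumps from $1$ to $1/2$ at $\mu=2$. For $\mu\ge3$, the upper bound $2/(\mu^2-3\mu+3)$ was obtained in \cite{BS}. The optimization in our proof is of the type used by Bugeaud and Liao \cite{BL} for expansions in an integer base.

\section{Preparatory results}

In this section $\K$ is $\R$, or $\Q_p$ with $p$ odd, or a field of Laurent series $\Q((\pi))$ with $|\pi|=e^{-1}$. Let $Y(\K)$ be the set of norms on $\K^2$ up to scalar factors. The norms are taken Euclidean in the first case and ultrametric in the other two. The distance between two norms $N,N'$ is
$$
\log\sup(N/N')+\log\sup(N'/N).
$$
Then $Y(\R)$ is the hyperbolic plane. In the ultrametric cases $Y(\K)$ is the Bruhat--Tits tree \cite[Chapter~II]{Ser}. Its vertices are the classes of lattices $\Lambda$, or equivalently the maximal orders $\operatorname{End}(\Lambda)$. The edges at $\Lambda$ correspond to the lines in the reduction of $\Lambda$ modulo the maximal ideal.

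A geodesic line of $Y(\K)$ consists of the norms which are diagonal in a given basis of $\K^2$. We identify its two ends with the directions of the basis vectors. The \emph{axis} of a non-scalar diagonalizable matrix is the line defined by its eigenvectors.

We call $(U,V)$ a \emph{balanced pair} if $U,V$ are anticommuting matrices in $M_2(\K)$ whose squares are scalars of absolute value $1$. For $\K=\R$ we allow absolute values in $[1/2,2]$. The matrices $U,V,UV$ then form a basis of the traceless matrices.

A balanced pair determines a point $\gamma(U,V)$ of $Y(\K)$. In the ultrametric case, the order with basis $1,U,V,UV$ has unit discriminant. It is therefore maximal, and $\gamma(U,V)$ is the corresponding vertex. In the real case, suitable multiples of $U$ and $V$ generate a dihedral group of order $8$, and $\gamma(U,V)$ is its invariant norm. In both cases $\gamma(U,V)$ lies on the axis of each of the matrices $U,V,UV$ which is diagonalizable over $\K$.

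\begin{lemma}\label{dist}
Let $(U,V)$ and $(U',V')$ be balanced pairs. Let $M$ be the matrix expressing $U',V',U'V'$ in the basis $U,V,UV$, and let $|M|$ be the largest absolute value of its entries. The distance from $\gamma(U,V)$ to $\gamma(U',V')$ equals $\log|M|$ in the ultrametric case. In the real case it equals $\log|M|+O(1)$, with an absolute constant.
\end{lemma}

\begin{proof}
On traceless matrices, the maximum norm in the basis $U,V,UV$ is the operator norm attached to $\gamma(U,V)$, up to bounded factors in the real case. Two norms at distance $d$ are diagonal in a common basis. In this basis one sees that the largest ratio of their operator norms is $e^d$, and that it is attained at a nilpotent matrix.
\end{proof}

\begin{lemma}\label{morse}
For every $C>0$ there are $L_0$ and $C'$ with the following property. Let $L\ge L_0$. Let $(P_m)_{m\in\Z}$ be points of $Y(\R)$ or of $Y(\Q_p)$ such that
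$$
|d(P_m,P_{m+h})-hL|\le C,\qquad m\in\Z,\ h=1,2 .
$$
Then there are a geodesic line $G$, parametrized by arc length, and real numbers $s_m$ with $d(P_m,G(s_m))\le C'$ and $|s_{m+1}-s_m-L|\le C'$ for all $m$.
\end{lemma}

\begin{proof}
Consider the broken geodesic through the points $P_m$. On each subpath of length less than $L-C$, arc length and distance differ by at most $3C$. We apply the local-to-global principle and the stability of quasi-geodesics in hyperbolic spaces \cite[Chapitre~3]{CDP}. They show that, for $L$ large in terms of $C$, the path lies within a distance depending only on $C$ of a geodesic line $G$. Let $G(s_m)$ be the projection of $P_m$. Then $|s_{m+h}-s_m|=hL+O_C(1)$ for $h=1,2$. Hence all the differences $s_{m+1}-s_m$ have the same sign.
\end{proof}

\section{An auxiliary result}\label{aux}

Let $D$ be the quaternion algebra over $\Q(t)$ generated by $i,j$ with
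$$
i^2=1-t^2,\qquad j^2=1+t^2,\qquad ij=-ji .
$$
Let $\cO$ be the $\Z[t,t^{-1}]$-order with basis $1,i,j,ij$. The letter $v$ stands for one of the places $0,\infty$ of $\Q(t)$, and $v'$ for the other one. Put $\pi_0=t$ and $\pi_\infty=1/t$. Since $1+t^2$ is a square in $\Q((\pi_v))$, we can identify the completion of $D$ at $v$ with $M_2(\Q((\pi_v)))$. We write $T_v$ for the corresponding tree. A \emph{square} of $T_\infty\times T_0$ is a product of two edges.

\begin{definition}
A \emph{frame} of sign $\sigma=\pm1$ is a pair $(I,J)$ of elements of $\cO$ with
$$
I^2=\sigma(1-t^2),\qquad J^2=1+t^2,\qquad IJ=-JI .
$$
The four pairs $(\pm I,\pm J)$ are regarded as the same frame.
\end{definition}

Given a frame, we put
$$
(I_0,J_0)=(I,J),\quad (I_\infty,J_\infty)=(I/t,J/t),\quad K_v=I_vJ_v,\quad \sigma_0=\sigma,\quad\sigma_\infty=-\sigma .
$$
The two places now play symmetric roles. We have $(I_{v'},J_{v'})=\pi_v^{-1}(I_v,J_v)$ and
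$$
I_v^2=\sigma_v(1-\pi_v^2),\qquad J_v^2=1+\pi_v^2,\qquad K_v^2=-\sigma_v(1-\pi_v^4).
$$
The \emph{centre} of the frame is the vertex $z=(z_\infty,z_0)$, where $z_v=\gamma(I_v,J_v)$. We call a vertex of $T_\infty\times T_0$ a \emph{centre} if it is the centre of some frame.

Modulo $\pi_v$, exactly two of $I_v,J_v,K_v$ have square $1$. Their eigenlines define four edges of $T_v$ at $z_v$. We call them the \emph{marked edges} of the frame, and we say that they have \emph{type} $I$, $J$ or $K$ accordingly. Type $K$ occurs only at the place where $\sigma_v=-1$. A square is \emph{good} if one of its corners is the centre of a frame for which both edges defining the square are marked.

The elements $\delta=i+j$ and $\kappa=ij$ anticommute and satisfy
\begin{equation}\label{eq:dk}
\delta^2=2,\quad \kappa^2=t^4-1,\quad 2i=\delta(1-t^2-\kappa),\quad 2j=\delta(1+t^2+\kappa).
\end{equation}
Let $\eta=\pm1$. The element $(1+\eta t\delta+t^2)\kappa$ anticommutes with $\delta$ and has square $t^8-1$. Hence there is a ring endomorphism $\Phi_\eta$ of $D$ with
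\begin{equation}\label{eq:Phi}
\Phi_\eta(t)=t^2,\qquad \Phi_\eta(\delta)=\delta,\qquad \Phi_\eta(\kappa)=(1+\eta t\delta+t^2)\kappa .
\end{equation}
It maps $\cO$ into itself, because \eqref{eq:dk} gives
$$
\Phi_\eta(i)=(1+t^2)i-\eta t\kappa,\qquad \Phi_\eta(j)=j-t^2i+\eta t\kappa .
$$

By the Skolem--Noether theorem, $\Phi_\eta$ acts on $M_2(\Q((\pi_v)))$ as the substitution $\pi_v\mapsto\pi_v^2$ followed by a conjugation. It therefore induces an embedding $\varphi_\eta$ of $T_v$ into itself which doubles distances and sends $\gamma(U,V)$ to $\gamma(\Phi_\eta U,\Phi_\eta V)$. It identifies the residue algebras at these two vertices. An edge at the first vertex is mapped to a path of length $2$ which starts with the corresponding edge at the second. We also write $\varphi_\eta$ for the resulting map of $T_\infty\times T_0$.

Let $o=(o_\infty,o_0)$, where $o_\infty=\gamma(\delta,\kappa/t^2)$ and $o_0=\gamma(\delta,\kappa)=\gamma(i,j)$. Take the two edges at $o_\infty$ given by the eigenlines of $\kappa/t^2$, and the two edges at $o_0$ given by the eigenlines of $j$. Let $\cB$ be the union of the four squares that they define.

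\begin{theorem}\label{plane}
For every sequence of signs $\eps$, the sets
$$
\cB_n=\varphi_{\eps_0}\circ\cdots\circ\varphi_{\eps_{n-1}}(\cB),\quad n\ge0,
$$
increase with $n$. Their union $\cP$ is a product of two geodesic lines, and every square of $\cP$ is good.
\end{theorem}

The proof requires four lemmas.

\begin{lemma}\label{unique}
Let $z$ be the centre of a frame. No other frame has centre $z$, and every element of $\cO$ lying in both orders $z_0$ and $z_\infty$ is a scalar.
\end{lemma}

\begin{proof}
The families $1,I,J,IJ$ and $1,i,j,ij$ have the same discriminant, so the first one is a basis of $\cO$. Let $W=c_0+c_1I+c_2J+c_3IJ$ be in $\cO$. Then $W$ lies in $z_0$ if and only if its coefficients are polynomials in $t$. Furthermore, $t^{-h}W$ lies in $z_\infty$ if and only if
$$
\deg c_0\le h,\qquad \deg c_1,\deg c_2\le h-1,\qquad \deg c_3\le h-2 .
$$
The case $h=0$ gives the second claim. The case $h=1$ shows that the members of any frame with centre $z$, being traceless, lie in $\Z I+\Z J$. Now $(c_1I+c_2J)^2=c_1^2I^2+c_2^2J^2$, and the first claim follows.
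\end{proof}

\begin{lemma}\label{move}
Let $e$ be a marked edge in $T_v$ of a frame with centre $z$. Let $z^*$ be the vertex obtained from $z$ on replacing $z_v$ by the other end of $e$.

{\rm(i)} If $e$ has type $I$ or $J$, then $z^*$ is the centre of a frame. Its sign is the same in the first case and opposite in the second. The new frame marks $e$, and it marks the same four edges of $T_{v'}$ as the old one. Those of them which had type $K$ now have type $I$ or $J$.

{\rm(ii)} If $e$ has type $K$, then $z^*$ is not a centre. The far ends of the two edges of type $K$ are the vertices $\gamma(I_{v'}\pm J_{v'},K_v)$.
\end{lemma}

\begin{proof}
(i) Write $\{U,V\}=\{I,J\}$, where $e$ has type $U$, and put
$$
g=\pi_v^{-1}(1\pm U_v)=\pi_{v'}\pm U_{v'}\in\cO .
$$
Then $gV$ anticommutes with $U$, and $(gV)^2=\pi_v^{-2}(1-U_v^2)V^2$. This equals $V^2$ if $U=I$, since then $\sigma_v=1$. It equals $-V^2$ if $U=J$. Thus replacing $V$ by $gV$ gives a frame of the stated sign. We call this replacement a \emph{move}.

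Choose a basis of a lattice representing $z_v$ which consists of eigenvectors of $U_v$. In this basis $V_v$ is antidiagonal with unit entries, and $g$ is diagonal with entries of valuations $-1$ and $1$. So $gV_v$ is antidiagonal with entries of valuations $-1$ and $1$. Hence $\gamma(U_v,gV_v)$ is a neighbour of $z_v$ on the axis of $U_v$. The two signs in $g$ give the two neighbours, and we choose the one along $e$. Since $e$ lies on the axis of $U_v$, the new frame marks it.

At the other place, $gV_{v'}\equiv\pm K_{v'}$ modulo $\pi_{v'}$. Hence the vertex $z_{v'}$ is unchanged, and the reductions of $V_{v'}$ and $K_{v'}$ are exchanged, up to sign. This proves (i).

(ii) Here $\sigma_{v'}=1$. The elements
$$
W_\pm=I_{v'}\pm J_{v'}=\pi_v^{-1}(I_v\pm J_v)
$$
of $\cO$ lie in $z_{v'}$ and have square $2$. Choose a basis of a lattice representing $z_v$ which consists of eigenvectors of $K_v$. The matrices $I_v\pm J_v$ are antidiagonal, integral and nonzero modulo $\pi_v$, and their square is $2\pi_v^2$. Their entries thus have valuations $0$ and $2$. These valuations occur in opposite orders for the two signs, because the sum $2I_v$ is invertible modulo $\pi_v$. So the vertices $\gamma(W_\pm,K_v)$ are the two neighbours of $z_v$ on the axis of $K_v$. One of the non-scalar elements $W_\pm$ therefore lies in both components of $z^*$. By Lemma~\ref{unique}, the vertex $z^*$ is not a centre.
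\end{proof}

\begin{lemma}\label{corners}
At least three corners of a good square are centres. The frame at each such corner marks both edges of the square, and frames at adjacent corners differ by a move.
\end{lemma}

\begin{proof}
Start from a frame which marks both edges. At most one of these edges has type $K$. If none has, we can move along either of them. If one has, we move along the other edge, after which Lemma~\ref{move}(i) allows us to move along the first. In both cases we reach three corners whose frames mark both edges. If the fourth corner is a centre, then by Lemma~\ref{move}(ii) the edges leading to it do not have type $K$. Its frame is then also obtained by a move, by Lemma~\ref{unique}.
\end{proof}

The next lemma is the heart of the construction. We write $\Phi,\varphi$ for $\Phi_\eta,\varphi_\eta$.

\begin{lemma}\label{child}
Let $(I,J)$ be a frame with centre $z$. Then $\varphi(z)$ is the centre of a frame $(\tilde I,\tilde J)$ of the opposite sign, which we call its \emph{child}. The image under $\varphi$ of a marked edge starts with an edge marked by the child. If the former has type $K$, then the latter has type $J$.
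\end{lemma}

\begin{proof}
Let $v$ be the place with $\sigma_v=-1$. Put $\pi=\pi_v$, $u=\pi+\pi^3$, $E=\Phi(I_v)$ and $F=\Phi(J_v)$. Then $E$ and $F$ are anticommuting traceless elements of $\cO$, and
$$
E^2=\pi^4-1,\qquad F^2=1+\pi^4,\qquad u^2-E^2=(1+\pi^2)(1+\pi^4).
$$
The ring $\cO/(1+\pi^4)\cO$ embeds in a quaternion algebra over the eighth cyclotomic field. In this algebra $E$ is traceless and $E^2=u^2=-2$. So it is a matrix algebra, in which we may take $E=\operatorname{diag}(u,-u)$. Then $F$ is antidiagonal and $F^2=0$. Thus $F$ has at most one nonzero entry, and $EF=\pm uF$. After changing the sign of $I$ if necessary, we conclude that $1+\pi^4$ divides $(u-E)F$ in $\cO$. Define elements of $\cO$ by
$$
\tilde J_v=\frac{(u-E)F}{1+\pi^4},\qquad
\tilde I_v=F-\pi\tilde J_v=\frac{(1-\pi^2+\pi E)F}{1+\pi^4}.
$$
Using $FE=-EF$ and $F^2=1+\pi^4$, we find
$$
\tilde J_v^{\,2}=\frac{u^2-E^2}{1+\pi^4}=1+\pi^2,\qquad
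\tilde I_v^{\,2}=\frac{(1-\pi^2)^2-\pi^2E^2}{1+\pi^4}=1-\pi^2,
$$
$$
\tilde I_v\tilde J_v=\frac{(1-\pi^2+\pi E)(u+E)}{1+\pi^4}=E,\qquad \tilde J_v\tilde I_v=-E .
$$
We have obtained a frame with $\tilde\sigma_v=1$. At the place $v$, it satisfies
\begin{equation}\label{eq:tr1}
\begin{gathered}
\Phi(I_v)=\tilde K_v,\qquad \Phi(J_v)=\tilde I_v+\pi_v\tilde J_v,\\
\Phi(K_v)=(\pi_v+\pi_v^3)\tilde I_v-(1-\pi_v^2)\tilde J_v .
\end{gathered}
\end{equation}
Dividing these identities by $\pi^2$, $\pi^2$ and $\pi^4$ respectively, we get
\begin{equation}\label{eq:tr2}
\begin{gathered}
\Phi(I_{v'})=\tilde K_{v'},\qquad \Phi(J_{v'})=\pi_{v'}\tilde I_{v'}+\tilde J_{v'},\\
\Phi(K_{v'})=(1+\pi_{v'}^2)\tilde I_{v'}+(\pi_{v'}-\pi_{v'}^3)\tilde J_{v'} .
\end{gathered}
\end{equation}
Hence the new frame has centre $\varphi(z)$. Up to signs, the images of $I,J,K$ reduce to $\tilde K,\tilde I,\tilde J$ at $v$, and to $\tilde K,\tilde J,\tilde I$ at $v'$. This gives the assertions on marked edges.
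\end{proof}

\begin{proof}[Proof of Theorem~\ref{plane}]
We first show that $\varphi$ maps a good square onto a union of four good squares. If a corner $z$ is a centre, then the small square at $\varphi(z)$ is good, by Lemmas~\ref{corners} and~\ref{child}.

Suppose that a corner $z^*$ is not a centre. Let $z$ be an adjacent corner, differing from $z^*$ at the place $v$. It is a centre, and the edge from $z$ to $z^*$ has type $K$, so $\sigma_v=-1$. By Lemma~\ref{child}, the first edge from $\varphi(z)$ towards $\varphi(z^*)$ has type $J$. Hence the midpoint $z_1$ of this side of the large square is a centre. The sign has changed twice, so the frame at $z_1$ has no edge of type $K$ in $T_{v'}$. We can therefore move from $z_1$ to the middle $c$ of the large square. Thus $c$ is the centre of a frame which marks the edge from $c$ to $z_1$.

The same argument applies to the other corner adjacent to $z^*$. It gives a frame with centre $c$ which marks the edge from $c$ to the midpoint $z_2$ of the other side ending at $\varphi(z^*)$. By Lemma~\ref{unique}, the two frames coincide. So the square with corners $c,z_1,\varphi(z^*),z_2$ is good.

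Next, we check that the four squares of $\cB$ are good. By Lemma~\ref{move}(ii), the centre of the frame $(i,j)$ is joined to $o$ by an edge of type $K$ in $T_\infty$. This frame also marks the eigenlines of $j$ at $o_0$, which accounts for two squares. Conjugation by $\delta$ fixes $o$ and exchanges the eigenlines of $\kappa$. It sends $(i,j)$ to the frame $(j-t^2\delta,\,i+t^2\delta)$, which again marks the eigenlines of $j$ at $o_0$. This accounts for the other two squares.

Finally, by \eqref{eq:Phi}, the map $\varphi_\eta$ fixes $o$, and $\Phi_\eta$ induces the identity on the residue algebras at $o_0$ and $o_\infty$. Hence $\varphi_\eta(\cB)\supset\cB$. The sets $\cB_n$ therefore increase. Each of them is a product of two segments of length $2^{n+1}$ with midpoints $o_\infty$ and $o_0$, and consists of good squares.
\end{proof}

We identify the vertices of $\cP$ with the points $(m,l)$ of $\Z^2$, where $m$ is the coordinate in $T_\infty$. We put $o$ at $(0,0)$ and the centre of $(i,j)$ at $(1,0)$. We record three facts from the proof. The map $\varphi_{\eps_0}\circ\cdots\circ\varphi_{\eps_{n-1}}$ sends a vertex $z$ of $\cB$ to $2^nz$. The frames at $(\pm1,0)$ have $IJ=\pm\kappa$. The frames at $(1,\pm1)$, which come from $(i,j)$ by moves of type $J$, have $J=\pm j$.

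\section{Proof of Theorem~\ref{main}}

The forms $f_\infty$ and $f_p$ do not change if we start the recursion \eqref{eq:rec} at a later index. We may thus assume that $L=\log q$ is as large as we wish. In this section the constants in $O(\cdot)$ depend only on $p$. Those in $\ll$ and $\gg$ may also depend on $q,a_0,b_0$ and $\eps$.

\subsection*{Specialization}
Identify $(x,y)\in\Q^2$ with $w=x+y\sqrt2$, and put $\bar w=x-y\sqrt2$. By \eqref{eq:dk} and the equality $a_n^2-2b_n^2=t_n^4-1$, there are ring homomorphisms $\rho_n:\cO\to M_2(\Q)$ such that
$$
\rho_n(t)=t_n,\qquad \rho_n(\delta)w=\sqrt2\,w,\qquad \rho_n(\kappa)w=(a_n+b_n\sqrt2)\,\bar w .
$$
Their images lie in $\frac12M_2(\Z[1/p])$. By \eqref{eq:rec} and \eqref{eq:Phi}, we have
\begin{equation}\label{eq:rho}
\rho_{n+1}=\rho_n\circ\Phi_{\eps_n}.
\end{equation}
Put $\K_\infty=\R$ and $\K_0=\Q_p$, so that $\rho_n(\pi_v)$ has absolute value $1/t_n$ in $\K_v$. A frame $\cF=(I,J)$ gives points
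$$
P_v^n(\cF)=\gamma(\rho_nI_v,\rho_nJ_v)\in Y(\K_v).
$$
If $\cF$ has centre $z$ in $\cP$, we write $P_v(z)$ for $P_v^0(\cF)$.

\subsection*{The image of the plane}
By Lemma~\ref{corners}, the frames at the corners of a square of $\cP$ are linked by moves, and two squares with a common side have a common corner which is a centre. Let $z=(m,l)$ and $z'=(m',l')$ be centres with $|m-m'|\le3$ and $|l-l'|\le3$. Their frames are then linked by a bounded number of moves. So the matrix which expresses one triple $I_v,J_v,K_v$ in terms of the other belongs to a fixed finite set of matrices over $\Z[t,t^{-1}]$.

By Lemma~\ref{dist} over $\Q((\pi_v))$, the least valuation of an entry of this matrix is $-|m-m'|$ for $v=\infty$, and $-|l-l'|$ for $v=0$. We substitute $t=q$ and apply Lemma~\ref{dist} over $\K_v$. For $q$ large, this gives
\begin{equation}\label{eq:local}
\begin{aligned}
d(P_\infty(z),P_\infty(z'))&=L|m-m'|+O(1),\\
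d(P_0(z),P_0(z'))&=L|l-l'|+O(1).
\end{aligned}
\end{equation}
If $(m,l)$ is not a centre, then its neighbours are, and we define $P_\infty(m,l)=P_\infty(m,l+1)$ and $P_0(m,l)=P_0(m+1,l)$. Then \eqref{eq:local} holds for all $z,z'$ in $\Z^2$ with $|m-m'|\le2$ and $|l-l'|\le2$.

By Lemma~\ref{morse}, each sequence $(P_\infty(m,l))_{m\in\Z}$ stays within $O(1)$ of a geodesic line. The sequences for $l$ and $l+1$ are termwise at distance $O(1)$, so this oriented line $G_\infty$ does not depend on $l$. In the same way we obtain a line $G_0$ in $Y(\Q_p)$. Thus $P_v(z)$ is within $O(1)$ of a point $G_v(s_v(z))$, and the map $\mathbf s=(s_\infty,s_0)$ satisfies
\begin{equation}\label{eq:steps}
\begin{aligned}
\mathbf s(m+1,l)-\mathbf s(m,l)&=(L,0)+O(1),\\
\mathbf s(m,l+1)-\mathbf s(m,l)&=(0,L)+O(1).
\end{aligned}
\end{equation}

Let $(r_\infty,r_0)$ be in $\R^2$. As long as one term of the sum $|s_\infty(z)-r_\infty|+|s_0(z)-r_0|$ exceeds $2L$, a suitable step in $\Z^2$ decreases the sum by at least $L/2$. This process stops, at a centre or at a neighbour of one. Consequently, there is a centre $z$ with
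\begin{equation}\label{eq:dense}
d(P_v(z),G_v(r_v))=O(L),\qquad v=0,\infty .
\end{equation}

\subsection*{The inequality}
Let $\ell_v,\ell_v'$ be linear forms over $\K_v$ vanishing on the two ends of $G_v$. With a suitable normalization of these forms, the point $G_v(r)$ is represented by the norm
$$
\|w\|_{v,r}=\max\bigl\{e^{r/2}|\ell_v(w)|,\ e^{-r/2}|\ell'_v(w)|\bigr\},
$$
up to a factor at most $\sqrt2$ in the real case. Here the absolute value is that of $\K_v$. We have $|\det(w,w')|\ll\|w\|_{v,r}\|w'\|_{v,r}$, uniformly in $r$.

Take $w\ne0$ in $\Z^2$ and $(r_\infty,r_0)$ in $\R^2$. Let $(I,J)$ be the frame at a centre $z$ satisfying \eqref{eq:dense}. The matrix $\rho_0(J)$ is a similarity of ratio $\sqrt{1+q^2}$ for the norm $P_\infty(z)$, and an isometry for $P_0(z)$. By \eqref{eq:dense}, its operator norm for $\|\cdot\|_{v,r_v}$ is $\ll1$.

Since $1+q^2$ is not a square, $\rho_0(J)$ has no rational eigenvector. Thus $N=\det(w,\rho_0(J)w)$ is a nonzero element of $\frac12\Z[1/p]$, and
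$$
\tfrac12\le|N|\cdot|N|_p\ll\|w\|_{\infty,r_\infty}^2\,\|w\|_{0,r_0}^2 .
$$
The infimum of $\|w\|_{v,r}^2$ over $r$ is $|\ell_v(w)\ell_v'(w)|$. We conclude that
\begin{equation}\label{eq:final}
|\ell_\infty(w)\ell'_\infty(w)|\cdot|\ell_0(w)\ell'_0(w)|_p\gg1 .
\end{equation}

\subsection*{The ends of the two lines}
It remains to show that $\ell_\infty\ell'_\infty$ is proportional to $f_\infty$, and $\ell_0\ell_0'$ to $f_p$.

Let $\tilde\cF$ be the child of a frame $\cF$ with respect to $\Phi_{\eps_h}$. The coefficients in \eqref{eq:tr1} and \eqref{eq:tr2} are fixed polynomials in the uniformizer. By \eqref{eq:rho} and Lemma~\ref{dist}, the points $P_v^{h+1}(\cF)$ and $P_v^h(\tilde\cF)$ are therefore at distance $O(1)$. We apply this for $h=n-1,\ldots,0$. For a frame $\cF$ with centre $z$ in $\cB$, we get
\begin{equation}\label{eq:desc}
d\bigl(P_v^n(\cF),\,G_v(s_v(2^nz))\bigr)=O(n),\qquad n\ge1 .
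\end{equation}

Take $v=\infty$ and $z=(\pm1,0)$. The two points $P^n_\infty(\cF)$ lie on the axis of $\rho_n(\kappa)$. By \eqref{eq:steps}, we have $s_\infty(2^nz)-s_\infty(0,0)=2^n(\pm L+O(1))$. So \eqref{eq:desc} shows that these two points tend to the two ends of $G_\infty$. Hence the axis of $\rho_n(\kappa)$ tends to $G_\infty$, and the eigenlines of $\rho_n(\kappa)$ tend to the ends of $G_\infty$. These eigenlines are the zeros of
$$
\det(w,\rho_n(\kappa)w)=b_nx^2-2a_nxy+2b_ny^2 .
$$
After division by $t_n^2$, this form tends to $f_\infty$.

Now take $v=0$ and $z=(1,\pm1)$. The two points $P_0^n(\cF)$ lie on the axis of $\rho_n(j)$, and $s_0(2^nz)-s_0(0,0)=2^n(\pm L+O(1))$. As before, the eigenlines of $\rho_n(j)$ in $\Q_p^2$ tend to the ends of $G_0$. By \eqref{eq:dk}, they are the zeros of
$$
2\det(w,\rho_n(j)w)=(a_n+1+t_n^2)x^2-4b_nxy+2(a_n-1-t_n^2)y^2 ,
$$
and this form tends $p$-adically to $f_p$. Theorem~\ref{main} now follows from \eqref{eq:final}. \qed

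\section{Proof of Theorem~\ref{dim}}

Fix $\mu$ with $2<\mu<3$. For $R>1$, put $\tau=1+(\mu-1)R$. Then
\begin{equation}\label{eq:opt}
\frac{(3-\mu)R-1}{(R-1)\tau}=\frac1\mu\Bigl(\frac2\tau-\frac{(\mu-1)(\mu-2)}{\tau-\mu}\Bigr).
\end{equation}
Differentiation in $\tau$ shows that the maximum of this quantity over $R>1$ is attained and equals $\Delta(\mu)$. The function $\Delta$ is continuous and strictly decreasing on $[2,3]$, and $\Delta(3)=0$.

\subsection*{The upper bound}
We show that the set of $\xi$ with $\htmu(\xi)>\mu$ has dimension at most $\Delta(\mu)$. By continuity, this gives all the upper bounds of the theorem. Since $\htmu(p\xi)=\htmu(\xi)$, we may assume that $|\xi|_p=1$.

For coprime integers $x\neq0$ and $y>0$, put $Q=|xy|^{1/2}$. Dividing a solution of the system defining $\htmu$ by its greatest common divisor, we see that
$$
\min_{Q\le X}\ Q\,|y\xi-x|_p\le X^{1-\mu}
$$
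for all large $X$. Let $(x_k,y_k)_{k\ge1}$ be the pairs which successively realize this minimum, starting from a sufficiently large one. Put $h_k=\log Q_k$ and $d_k=\frac12\log|x_k/y_k|$. The sequence $(h_k)$ is increasing, $p\nmid x_ky_k$, and
\begin{equation}\label{eq:lam}
|\xi-x_k/y_k|_p\le e^{-\lambda_k},\qquad \lambda_k=h_k+(\mu-1)h_{k+1}.
\end{equation}

For $l>k$, the integer $x_ky_l-x_ly_k$ is nonzero and has $p$-adic absolute value at most $e^{-\lambda_k}$. Its usual absolute value is at most $2\exp(h_k+h_l+|d_k-d_l|)$. Hence
$$
|d_k-d_l|\ge(\mu-1)h_{k+1}-h_l-\log2 .
$$
If $h_k$ and $h_l$ lie in $[H,\mu H/2]$, the right hand side is at least $(\mu/2-1)H-\log2$. As $|d_k|\le h_k$, such an interval contains only $O_\mu(1)$ of the $h_k$. Thus $k=O_\mu(\log h_k)$.

Suppose that $(x_k,y_k)$ and the integer parts of $\log|x_{k+1}|$ and $\log y_{k+1}$ are given. By \eqref{eq:lam}, the pair $(x_{k+1},y_{k+1})$ is a primitive point of a given lattice of covolume $\gg e^{\lambda_k}$. It lies in a given rectangle centred at $0$ of area $\ll e^{2h_{k+1}}$. If this rectangle contains two independent lattice points, then it contains $\ll e^{2h_{k+1}-\lambda_k}$ lattice points. Otherwise it contains at most two primitive ones. So, when $(x_1,y_1)$ and all these integer parts are given, there are at most $e^{N_k+O(k)}$ possibilities for $(x_k,y_k)$, where
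$$
N_k=\sum_{l<k}\max\{0,(3-\mu)h_{l+1}-h_l\}\le(3-\mu)h_k .
$$

We claim that $\liminf N_k/\lambda_k\le\Delta(\mu)$. Suppose that $N_k\ge\Delta'\lambda_k$ for all large $k$, with $\Delta'>0$. Put $\nu=\limsup N_k/h_k<1$ and $R=\limsup h_{k+1}/h_k$. Then
$$
\Delta'(1+(\mu-1)R)\le\nu .
$$
The ratio $N_k/h_k$ does not increase at the steps where $N_{k+1}=N_k$. There are infinitely many other steps, and at these
$$
\frac{N_{k+1}}{h_{k+1}}=3-\mu-\Bigl(1-\frac{N_k}{h_k}\Bigr)\frac{h_k}{h_{k+1}} .
$$
Hence $\nu\le3-\mu-(1-\nu)/R$, that is, $\nu(R-1)\le(3-\mu)R-1$. This forces $R>1$, and \eqref{eq:opt} gives $\Delta'\le\Delta(\mu)$, as claimed.

Fix $\eta>0$ and one of the countably many initial pairs $(x_1,y_1)$. For an integer $H$, consider all the fractions $x_k/y_k$ which occur, for some $\xi$, with $\lfloor\lambda_k\rfloor=H$ and $N_k\le(\Delta(\mu)+\eta)\lambda_k$. There are $e^{O(\log^2H)}$ choices for $k$ and the integer parts. So there are at most $e^{(\Delta(\mu)+\eta+o(1))H}$ such fractions. By the claim, every $\xi$ with this initial pair lies within $e^{-H}$ of one of them for infinitely many $H$. The Hausdorff--Cantelli lemma bounds the dimension by $\Delta(\mu)+\eta$.

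\subsection*{The lower bound}
Let $R$ maximize \eqref{eq:opt}. Put $\nu=((3-\mu)R-1)/(R-1)$, so that $0<\nu<1$ and $\nu/\tau=\Delta(\mu)$. For $k\ge k_0$, with $k_0$ large, we now set
$$
N_k=\lfloor\nu R^k\rfloor,\qquad\lambda_k=\lfloor\tau R^k\rfloor,\qquad n_k=N_{k+1}-N_k-1 .
$$
We construct coprime positive integers $x_k,y_k$ with $p\nmid y_k$ and $p^{N_k}\le y_k\le2p^{N_k}$. We start from any such pair for $k=k_0$, and we require that
\begin{equation}\label{eq:det}
x_{k+1}y_k-x_ky_{k+1}=p^{\lambda_k}.
\end{equation}
This condition confines $y_{k+1}$ to a residue class modulo $y_k$. The allowed interval contains $p^{n_k}$ consecutive members of this class, and they represent all the classes modulo $p^{n_k}$. We choose $y_{k+1}$ uniformly at random among those which are prime to $p$. Then \eqref{eq:det} defines $x_{k+1}$ and shows that it is prime to $y_{k+1}$.

The fractions $x_k/y_k$ tend to a $p$-adic number $\xi$ with $|y_k\xi-x_k|_p=p^{-\lambda_k}$. In $\R$, the differences
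$$
\frac{x_{k+1}}{y_{k+1}}-\frac{x_k}{y_k}=\frac{p^{\lambda_k}}{y_ky_{k+1}}
$$
are $\asymp p^{2(1-\nu)R^{k+1}}$, because $\tau=2R-\nu(R-1)$. It follows that $Q_k=(x_ky_k)^{1/2}\asymp p^{R^k}$. For $Q_k\le X<Q_{k+1}$, multiply $(x_k,y_k)$ by the largest power of $p$ not exceeding $X/Q_k$. The resulting pair satisfies $|xy|^{1/2}\le X$ and
$$
|y\xi-x|_p\ll p^{-\lambda_k}Q_k/X\asymp Q_{k+1}^{1-\mu}/X\le X^{-\mu}.
$$
Hence $\htmu(\xi)\ge\mu$ whenever $\xi$ is irrational.

Let $\mathfrak m$ be the law of $\xi$. We have $\lambda_k+n_k\le\lambda_{k+1}$. Given $(x_k,y_k)$ and $0\le s\le n_k$, the class of $\xi$ modulo $p^{\lambda_k+s}$ determines that of $y_{k+1}$ modulo $p^s$. So a ball of radius $p^{-\lambda_k-s}$, with $0\le s\le\lambda_{k+1}-\lambda_k$, has measure at most
$$
p^{-N_k-\min\{s,n_k\}+O(k)} .
$$
Since $N_k/\lambda_k$ tends to $\Delta(\mu)<1$, every ball of radius $r$ has measure at most $r^{\Delta(\mu)-o(1)}$ as $r\to0$. Therefore $\mathfrak m$ vanishes on all sets of dimension less than $\Delta(\mu)$.

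By the upper bound and the strict monotonicity of $\Delta$, the set where $\htmu>\mu$ is a countable union of such sets. Thus $\htmu(\xi)=\mu$ for $\mathfrak m$-almost all $\xi$, and this level set has dimension at least $\Delta(\mu)$. \qed

\begin{thebibliography}{99}

\bibitem{ANL} F. Adiceam, E. Nesharim and F. Lunnon, \emph{On the $t$-adic Littlewood conjecture}, Duke Math. J. 170 (2021), 2371--2419.

\bibitem{Bac} R. Bacher, \emph{La suite de Thue--Morse et la cat\'egorie Rec}, C. R. Math. Acad. Sci. Paris 342 (2006), 161--164.

\bibitem{BB} D. Badziahin and Y. Bugeaud, \emph{Multiplicative $p$-adic approximation}, Michigan Math. J. 71 (2022), 121--143.

\bibitem{BL} Y. Bugeaud and L. Liao, \emph{Uniform Diophantine approximation related to $b$-ary and $\beta$-expansions}, Ergodic Theory Dynam. Systems 36 (2016), 1--22.

\bibitem{BM} Y. Bugeaud and B. de Mathan, \emph{Simultaneous multiplicative rational approximation to a real and a $p$-adic numbers}, J. Number Theory 279 (2026), 564--578.

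\bibitem{BS} Y. Bugeaud and J. Schleischitz, \emph{Classical and uniform exponents of multiplicative $p$-adic approximation}, arXiv:2105.11779.

\bibitem{CV} P.-E. Caprace and J. Vast, \emph{Fractal anti-tori}, arXiv:2606.03616.

\bibitem{CSD} J. W. S. Cassels and H. P. F. Swinnerton-Dyer, \emph{On the product of three homogeneous linear forms and indefinite ternary quadratic forms}, Philos. Trans. Roy. Soc. London Ser. A 248 (1955), 73--96.

\bibitem{CDP} M. Coornaert, T. Delzant and A. Papadopoulos, \emph{G\'eom\'etrie et th\'eorie des groupes}, Lecture Notes in Math. 1441, Springer, 1990.

\bibitem{EK} M. Einsiedler and D. Kleinbock, \emph{Measure rigidity and $p$-adic Littlewood-type problems}, Compos. Math. 143 (2007), 689--702.

\bibitem{HS} Q. Huang and R. Shi, \emph{Bounded diagonal orbits in homogeneous spaces over function fields}, J. Mod. Dyn. 22 (2026), 309--320.

\bibitem{LS} L. Lai and J. Sprang, \emph{On the $P(t)$-adic Littlewood conjecture in odd characteristics}, arXiv:2606.00633.

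\bibitem{Mar} G. A. Margulis, \emph{Problems and conjectures in rigidity theory}, in: Mathematics: Frontiers and Perspectives, Amer. Math. Soc., 2000, 161--174.

\bibitem{MT} B. de Mathan and O. Teuli\'e, \emph{Probl\`emes diophantiens simultan\'es}, Monatsh. Math. 143 (2004), 229--245.

\bibitem{Sch} J. Schleischitz, \emph{Topology of uniform mixed Littlewood type problems}, arXiv:2612.23536.

\bibitem{Ser} J.-P. Serre, \emph{Trees}, Springer, 1980.

\bibitem{Tom} G. Tomanov, \emph{Values of decomposable forms at $S$-integer points and tori orbits on homogeneous spaces}, arXiv:math/0507613; Duke Math. J. 138 (2007), 533--562.

\bibitem{WW} Z. W. Wang and Y. Wei, \emph{Inhomogeneous bounded orbits of diagonal groups}, arXiv:2612.46066.

\end{thebibliography}

\end{document}
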